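# A nested-loop approach to the six-vertex model on random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the six-vertex model on random planar tetravalent maps, with a weight $\omega\ge0$ per alternating vertex. Cutting a configuration along the level lines of its height function gives a fixed point condition, from which we derive an exact identity valid for arbitrary height-dependent weights. We then prove the phase diagram predicted in the physics literature. The partition function in size $n$ is of order $\mu^n/(n\log n)^2$ on the whole line $0\le\omega\le2$, and of order $\mu^n n^{-5/2}$ for $\omega>2$. The transition at $\omega=2$ is of infinite order. Heights are localized for $\omega>2$. For $\omega\le2$ they spread on the scale $\log n$, and their empirical distribution in a single large map converges to a logistic law.

## 1. Introduction and main results

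### 1.1. General introduction

In the six-vertex model, the edges of a tetravalent graph are oriented so that two edges enter and two edges leave each vertex. In the plane, such an orientation is the gradient of an integer height function on the faces. We give a weight $\omega$ to the *alternating* vertices, around which the edges read in, out, in, out, and a weight $1$ to the others. On the square lattice this is the F model, whose free energy has a transition of infinite order at $\omega=2$ [1]. Convergence of its height function to the Gaussian free field was recently proved for $\sqrt3\le\omega\le2$ [2].

When the graph is itself a random planar map, the model is a discretization of two-dimensional quantum gravity coupled to matter of central charge $c=1$. At this borderline value, pure power laws are expected to acquire logarithmic corrections.

Borot, Bouttier and Guitter [3] introduced the *gasket decomposition* for $O(n)$ loop models. One erases the content of the outermost loops, and is left with an ordinary random map whose face weights solve a fixed point condition. Here we apply their idea to level lines, letting the weights depend on the height. This extra freedom gives access to the fluctuations of the height profile.

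### 1.2. Previously known results on the model

Let $Q_n(\omega)$ be the partition function of rooted configurations with $n$ tetravalent vertices. Kostov [4] and Zinn-Justin [5] solved the model by matrix integral methods. They predicted the $c=1$ behavior for all $0\le\omega\le2$, with a compactification radius depending on $\omega$.

Bousquet-Mélou and Elvey Price [6] proved the corresponding asymptotics of $Q_n$ at the two points $\omega=0$ and $\omega=1$, where the solution is hypergeometric. Kostov's parametrization by theta functions was established for all $\omega$ by Elvey Price and Zinn-Justin [7], and by another method in [8]. To our knowledge, the asymptotics for general $\omega$ and the nature of the transition have remained predictions.

We also recall that Elvey Price has announced in talks an exact formula for the height difference between two random vertices, with a limit law on the scale $\log n$. We know of no written version, and we claim no priority for the averaged two-point formula (2.6) below. An averaged two-point law does not determine the profile of an individual map, which is the object of our third result.

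### 1.3. Overview of the paper

Write $\omega=2\cos\lambda$ with $0\le\lambda\le\pi/2$ if $\omega\le2$. If $\omega>2$, write $\omega=2\cosh\eta$ with $\eta>0$, and set $\lambda=\mathrm i\eta$. Let
$$\mu_*(\omega)=\frac{16\,\lambda\cos^3(\lambda/2)}{\sin(\lambda/2)} .\tag{1.1}$$
This is even in $\lambda$, hence analytic in $\omega$ across $\omega=2$. We prove the following three statements.

**• Asymptotic enumeration.** For $0\le\omega\le2$,
$$Q_n\sim4\pi(\pi-\lambda)\,\frac{\mu^n}{n^2\log^2n},\qquad \mu=\mu_*(\omega).\tag{1.2}$$
For $\omega>2$,
$$Q_n\sim C\,\mu^n\,n^{-5/2},\tag{1.3}$$
with $C>0$ and $\mu=\mu(\omega)$ given in Section 4.3.

**• Transition of infinite order.** The free energy $\log\mu(\omega)$ is $C^\infty$ on $[0,\infty)$, and analytic except at $\omega=2$. As $\omega\downarrow2$,
$$\log\mu(\omega)-\log\mu_*(\omega)\sim-\frac{4\pi^2}{e^2\,\eta}\;e^{-\pi^2/\eta}.\tag{1.4}$$

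**• Height profile.** Draw a configuration of size $n$ with probability proportional to its weight, and view its heights on the vertices of the dual quadrangulation. Let $m_n$ be their median. For $0\le\omega\le2$, let $\Pi_n(y)$ be the fraction of vertices of height at most $m_n+y\log n/(2\pi(\pi-\lambda))$. Then
$$\sup_{y\in\mathbb R}\Big|\Pi_n(y)-\frac1{1+e^{-y}}\Big|\longrightarrow0\quad\text{in probability.}\tag{1.5}$$
For $\omega>2$, the height difference between two uniform vertices converges in law, without normalization, to the distribution (5.1), which has exponential tails.

At $\omega=0$ and $\omega=1$, (1.2) gives back the growth rates $4\pi$ and $4\sqrt3\pi$ of [6].

Section 2 defines the model, states two exact identities and describes the gasket decomposition. These identities are proved in Section 3. Section 4 derives the phase diagram, and Section 5 treats the heights. Section 6 concludes. Appendix A collects what we need about theta functions.

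## 2. The six-vertex model on tetravalent maps: combinatorics

### 2.1. Definition of the model

We work on the dual map. A *configuration* of size $n\ge1$ is a planar quadrangulation with $n$ faces, whose $n+2$ vertices carry integer heights differing by exactly $1$ along each edge. A face is *flat* if its heights read $(k,k+1,k,k+1)$, and *sloped* otherwise. Orienting each dual edge with the higher vertex on its left gives a six-vertex configuration, in which the alternating vertices are the flat faces.

A configuration is *rooted* if it has a marked edge, with heights $0$ and $1$. Then $Q_n$ is the sum of $\omega^{\#\text{flat faces}}$ over rooted configurations of size $n$. For instance $Q_1=2+2\omega$. We set $Z_n=Q_n/(2n)$.

We now give a weight $u_k$ to each vertex of height $k$, and sum over unrooted configurations with unnormalized heights:
$$\mathcal F=\sum\frac{t^{\,n}\,\omega^{\#\text{flat faces}}}{|\mathrm{Aut}|}\prod_vu_{h(v)},\qquad G_{k,l}=\frac{\partial^2\mathcal F}{\partial u_k\,\partial u_l}.\tag{2.1}$$
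The $G_{k,l}$ are power series in $t$ with polynomial coefficients. For $J\subset\mathbb Z$ write $\partial_J=\sum_{k\in J}\partial/\partial u_k$. Everything in this paper rests on the following relation.

**• Level identity.** Let $I$ be a finite nonempty interval of integers, and let $A$ and $B$ be the sets of integers below and above $I$. Then
$$\partial_A\partial_B\mathcal F=-\log\Big(1-\prod_{k\in I}r_k\Big),\qquad r_k=t\,u_k\exp\Big(\sum_lG_{k,l}\Big).\tag{2.2}$$

When all $u_k$ equal $1$, we write $G_{k,l}=G_{l-k}$. All the $r_k$ are then equal to
$$q=t\,e^{X(t)},\qquad X(t)=\sum_mG_m=\sum_{n\ge1}(n+1)(n+2)Z_n\,t^n.\tag{2.3}$$
Let $\alpha=(\pi-\lambda)/2$, so that $\omega=-2\cos2\alpha$. With $D=q\,\partial_q$, define
$$S(q)=1+4\tan\alpha\sum_{m\ge1}\frac{q^m\sin2m\alpha}{1-q^m},\qquad T(q)=\frac{DS}{2(\omega+2)S^2}.\tag{2.4}$$
The coefficients of these series are polynomials in $\omega$.

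**• Solution for uniform weights.** When all $u_k$ equal $1$,
$$t=T(q),\tag{2.5}$$
$$G_m=\delta_{m,0}X+2E_m-E_{m-1}-E_{m+1},\tag{2.6}$$
where $E_0=-\log S(q)$ and $E_m=\log(1-q^{|m|})$ for $m\neq0$.

Up to notation, (2.5) is the parametrization of [4,7]. We rederive it because we need to know that its parameter $q$ is the series (2.3).

All these identities are polynomial in $\omega$ and the $u_k$ at each order in $t$. It therefore suffices to prove them for
$$\omega=\nu^2+\nu^{-2}\ \text{ with }\ \nu=e^{\eta/2}>1,\qquad u_k\in[1/2,2],\qquad t>0\ \text{small}.$$
We assume this until the end of Section 3.

### 2.2. The gasket decomposition

Split each face by a diagonal joining two vertices of equal height. There is one choice for a sloped face and two for a flat face. Every resulting triangle has one *horizontal* side, and its apex lies one unit above or below that side. Give it the weight $a_+=\sqrt t\,\nu$ or $a_-=\sqrt t/\nu$ accordingly. A sloped face then receives $a_+a_-=t$, and a flat face receives $a_+^2+a_-^2=\omega t$, as required. This splitting is the one used in [4].

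Glued along their non-horizontal sides, the triangles form closed *rings*, each carrying one level line. This is a loop model with non-symmetric weights, in the spirit of [3, Section 7.1].

Let $F^{(k)}_p$ count such triangulations with a boundary made of $p$ horizontal edges at height $k$, with $F_0^{(k)}=u_k$. The *gasket* is the connected component of the boundary in the graph of horizontal edges. It is an arbitrary planar map with a boundary of length $p$.

Each inner face of the gasket, say of degree $p\ge1$, is lined by one ring. The other side of that ring has some length $p'\ge0$ and lies at height $k\pm1$. Once an edge of the face is marked, there are $\binom{p+p'-1}{p'}$ such rings. The inside of the ring is again a triangulation with a boundary. As in [3], this decomposition is reversible.

Hence $F_p^{(k)}$ counts ordinary planar maps with a boundary, with a weight $u_k$ per vertex and face weights given by the fixed point condition
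$$g_p^{(k)}=\sum_{p'\ge0}\binom{p+p'-1}{p'}\Big(a_+^p\,a_-^{p'}F^{(k+1)}_{p'}+a_-^p\,a_+^{p'}F^{(k-1)}_{p'}\Big).\tag{2.7}$$
The numbers of maps and of height functions grow at most exponentially. So, for small $t$, we have $|F_p^{(k)}|\le C^{p+1}$ and $|g_p^{(k)}|\le(C\sqrt t)^p$. These bounds are uniform in $k$ and in complex $u_l$ of modulus at most $3$.

### 2.3. Reminders on maps without loops

We use the following classical facts [9,10,11]. Consider planar maps with a weight $u\in[1/2,2]$ per vertex and weights $0\le g_p\le\delta^p$ per face of degree $p$, where $\delta$ is small enough.

(i) The generating function of maps with a boundary of length $p$ is $\int x^p\rho(dx)$. The measure $\rho$ has mass $u$ and density $M(x)\sqrt{(x-\gamma_-)(\gamma_+-x)}$ on a segment $[\gamma_-,\gamma_+]\subset[-3,3]$, where $M$ is analytic near $[-3,3]$. The quantities $M,\gamma_\pm$ extend as bounded analytic functions of the weights to a fixed complex neighborhood. On the segment,
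$$2\,\mathrm{p.v.}\!\int\frac{\rho(dx')}{x-x'}=x-\sum_{p\ge1}g_p\,x^{p-1}.\tag{2.8}$$

(ii) At fixed face weights, $\partial_u\rho$ is the arcsine law $\sigma$ of $[\gamma_-,\gamma_+]$.

(iii) Maps with an ordered pair of distinct marked unweighted vertices, counted with the factor $1/|\mathrm{Aut}|$, have the generating function $\log\big((\gamma_+-\gamma_-)^2/16u\big)$.

Recall also that $\int\log|x-x'|\,\sigma(dx)=\log\big((\gamma_+-\gamma_-)/4\big)$ for every $x'$ in the segment.

## 3. Solving the fixed point condition

### 3.1. Equations for the resolvents

Let $\rho_k$ and $\sigma_k$ be the measures of Section 2.3 at height $k$. By (2.7),
$$\sum_pg_p^{(k)}x^{p-1}=\int\frac{a_+\,\rho_{k+1}(dx')}{1-a_+x-a_-x'}+\int\frac{a_-\,\rho_{k-1}(dx')}{1-a_-x-a_+x'} .$$
Set $x_0=1/(a_++a_-)$ and $s=-\nu^{-2}=e^{-2\mathrm i\alpha}$. At height $k$ we use the variable $\xi=s^k(x_0-x)$. If $x$ is at height $k$ and $x'$ at height $k+1$, then
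$$1-a_+x-a_-x'=a_+s^{-k}(\xi-\xi').\tag{3.1}$$

Let $C_k$ be the support of $\rho_k$ in the variable $\xi$. Since $x_0$ is large and $s<0$, the segments $C_k$ and $C_{k+1}$ lie on opposite sides of $0$. In terms of the resolvents $W_k(\xi)=\int\rho_k(d\xi')/(\xi-\xi')$, equation (2.8) becomes
$$W_k(\xi+\mathrm i0)+W_k(\xi-\mathrm i0)-W_{k+1}(\xi)-W_{k-1}(\xi)=s^{-2k}\xi-x_0s^{-k},\qquad\xi\in C_k.\tag{3.2}$$

We treat these equations by gluing sheets, a standard device for chains of matrices. For each half-integer $j$, take a Riemann sphere slit along $C_{j-1/2}$ and $C_{j+1/2}$. Glue the sheets $k\pm\frac12$ crosswise along $C_k$, and call $\Sigma$ the resulting surface.

The surface $\Sigma$ is planar and has two ends. Each sheet $k+\frac12$ contains the annulus $4<|x|<5$ around $C_k$. These annuli are disjoint, separate the two ends, and have the same modulus. So $\Sigma$ is conformally equivalent to $\mathbb C^*$. Choose a coordinate $z$ tending to $0$ as $j\to+\infty$, and let $z_j$ be the position of the point $\xi=\infty$ of sheet $j$.

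Complex conjugation on the sheets is an antiholomorphic involution of $\Sigma$. One component of its fixed locus runs from one end to the other and visits the points $z_j$ in order. After a rotation, the $z_j$ are therefore positive and decreasing.

### 3.2. The two-point function for arbitrary weights

Fix $l$, and denote by a dot the derivative with respect to $u_l$. The signed measure $\dot\rho_k$ has mass $\delta_{k,l}$. By (i) and Cauchy's estimates, its density with respect to $\sigma_k$ is bounded uniformly in $k$.

We decompose a configuration counted by $G_{k,l}$ around the gasket of the marked vertex of height $k$. There are three cases.

- The second marked vertex is in the same gasket. This case is counted by (iii).
- It lies inside a face of degree $p\ge1$. By (ii), this contributes $\frac1p\,\dot g^{(k)}_p\int x^p\sigma_k(dx)$.
- The gasket is a single vertex, surrounded by a ring of $p'\ge1$ triangles. This contributes $\frac1{p'}\big(a_-^{p'}\dot F_{p'}^{(k+1)}+a_+^{p'}\dot F_{p'}^{(k-1)}\big)$.

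The last two cases combine into the expansions of two logarithms. We obtain
$$G_{k,l}=-\delta_{k,l}\log u_k+\int\Phi_k(x)\,\sigma_k(dx),\tag{3.3}$$
where
$$\Phi_k(x)=2\!\int\!\log|x-x'|\,\dot\rho_k(dx')-\!\int\!\log(1-a_+x-a_-x')\,\dot\rho_{k+1}(dx')-\!\int\!\log(1-a_-x-a_+x')\,\dot\rho_{k-1}(dx').$$
Differentiating (2.8) with respect to $u_l$ shows that $\Phi_k$ is constant on the support of $\sigma_k$.

On sheet $j$, define
$$U_j(\xi)=\int\log|\xi-\xi'|\,(\dot\rho_{j-1/2}-\dot\rho_{j+1/2})(d\xi').$$
By (3.1), the difference $U_{k+1/2}-U_{k-1/2}$ is equal on $C_k$ to a constant $\tilde G_{k,l}$, and
$$G_{k,l}=\tilde G_{k,l}-\delta_{l,k}\log\big(u_k|s|^{2k}\big)-\delta_{l,k+1}\log\big(a_+|s|^{-k}\big)-\delta_{l,k-1}\log\big(a_+|s|^{1-k}\big).\tag{3.4}$$

Choose constants $c_j$ with $c_{k-1/2}-c_{k+1/2}=\tilde G_{k,l}$, and let $H=U_j+c_j$ on sheet $j$. This function has the following properties.

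- It is continuous across the cuts. It is also harmonic across them, by the derivative of (3.2). The branch points are removable singularities.
- At infinity on sheet $j$, it equals $(\delta_{l,j-1/2}-\delta_{l,j+1/2})\log|\xi|+c_j+o(1)$.
- It is bounded near both ends of $\Sigma$. Indeed $\sum_kG_{k,l}$ converges, and for $k\neq l$ the measures $\dot\rho_k$ have mass zero and uniformly bounded potentials.

By Liouville's theorem,
$$H=\log|z-z_{l-1/2}|-\log|z-z_{l+1/2}|+\text{const}.$$
Set $E(j,j')=\log|z_j-z_{j'}|$ for $j\ne j'$, and $E(j,j)=\lim_{z\to z_j}\log|(z-z_j)\,\xi|$. Reading off $c_j$ at $z=z_j$ gives
$$\tilde G_{k,l}=E(k-\tfrac12,l-\tfrac12)-E(k-\tfrac12,l+\tfrac12)-E(k+\tfrac12,l-\tfrac12)+E(k+\tfrac12,l+\tfrac12).\tag{3.5}$$

Sums of (3.5) telescope. First, $\sum_l\tilde G_{k,l}=\log(z_{k+1/2}/z_{k-1/2})$. Since $a_+^2|s|=t$, the three corrections in (3.4) add up to $-\log(tu_k)$. Therefore
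$$r_k=z_{k+1/2}/z_{k-1/2}.$$
Second, for half-integers $j<j'$,
$$\sum_{k<j,\ l>j'}G_{k,l}=-\log(1-z_{j'}/z_j).$$
Together these prove the level identity (2.2).

### 3.3. The case of uniform weights

Now let all $u_k=1$, and follow the method of [4]. The map sending $\xi$ on sheet $j$ to $s\xi$ on sheet $j+1$ is an automorphism of $\Sigma$. It preserves each end and sends $z_j$ to $z_{j+1}$, so it is $z\mapsto qz$. Normalize $z_{1/2}=1$, and write $z=e^{2\mathrm iv}$ and $q=e^{2\pi\mathrm i\tau}$. We use the theta function $\theta=\theta_1$ of Appendix A, and set $L=\theta'/\theta$. Then $S=\tan\alpha\,L(\alpha)$.

Let $P(\xi)=p_1\xi+p_0$, with $p_1=-1/(1-s^2)$ and $p_0=x_0/(1-s)$. On sheet $k+\frac12$, set
$$Y=W_k-W_{k+1}+s^{-k}P(s^{-k}\xi).$$
By (3.2), $Y$ is meromorphic on $\Sigma$. The only poles of $\xi$ and $Y$ are simple poles at the $z_j$. Under $v\mapsto v+\pi\tau$, these functions are multiplied by $s$ and $s^{-1}$ respectively. An elliptic function with at most one simple pole per period cell is constant, so
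$$\xi\propto\frac{\theta(v+\alpha)}{\theta(v)},\qquad Y\propto\frac{\theta(v-\alpha)}{\theta(v)}.$$

Near $v=0$ we thus have $\xi=R\,(1/v+L(\alpha)+O(v))$ for some $R$, and $Y\propto1/v-L(\alpha)+O(v)$. Matching with $Y=P(\xi)+O(1/\xi)$ gives
$$R=\frac{x_0(1+s)}{2L(\alpha)},\qquad \xi Y=p_1R^2\big(L'(\alpha)-L'(v)\big).\tag{3.6}$$
The second formula holds because both sides are elliptic, have the same double pole, and vanish at $\pm\alpha$.

The form $Y\,d\xi$ has no residues. Its period around a cut is $\pm2\pi\mathrm i$, because $\rho_0$ has mass $1$. We compute this period on a horizontal line along which both $v$ and $v+\alpha$ have imaginary part in $(0,\pi\operatorname{Im}\tau)$. Such a line exists since $q$ is small. By the Fourier series (A.1),
$$\pm2\pi\mathrm i=p_1R^2\int_{v_0}^{v_0+\pi}\big(L'(\alpha)-L'(v)\big)\big(L(v+\alpha)-L(v)\big)\,dv=-4\pi\,p_1R^2\,DL(\alpha).$$
Now $(1+s)/(1-s)=-\mathrm i\cot\alpha$ and $x_0^{-2}=(\omega+2)t$. The last equation therefore reads $t=\pm T(q)$. The sign is $+$ because $q\sim t$ and $T(q)\sim q$. This proves (2.5).

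For $|m|\ge2$, formula (2.6) is (3.5) with $z_j=q^{j-1/2}$. Next, (3.6) gives $E(\frac12,\frac12)=\log|2R|=-\log(a_+S)$. Inserting this in (3.4) and (3.5) yields
$$G_{\pm1}=\log\frac{S\,(1-q)^2}{1-q^2}.$$
Finally $G_0$ follows from $\sum_mG_m=X$. This completes the proof of (2.6).

## 4. Exact phase diagram

From now on $\omega\ge0$ is arbitrary and all $u_k$ equal $1$, so the coefficients of $X$ are nonnegative. Let $t_c>0$ be its radius of convergence, and set
$$D_t=t\,\partial_t,\qquad\chi(t)=D_t\log q=1+\sum_{n\ge1}n(n+1)(n+2)Z_n\,t^n.$$

### 4.1. Location of the singularity

By (2.2), $-\log(1-q)=\sum_{k<0<l}G_{k,l}$. The coefficient of $t^n$ in this sum is at most $n+1$ times that of $X$. Hence $q<1$ on $[0,t_c)$, and $q$ increases to a limit $q_c\le1$. In particular $t_c\le1$ and $X(t_c)<\infty$. Since $Z_1>0$, (2.3) also gives
$$|q(t)|<q_c\qquad\text{for }|t|\le t_c,\ t\ne t_c.\tag{4.1}$$

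Appendix A shows that $T$ is analytic on $[0,1)$. Since $T(q(t))=t$, we have $T'>0$ on $[0,q_c)$. If $q_c<1$, then $T'(q_c)=0$: otherwise $X$ would be analytic at $t_c$, contradicting Pringsheim's theorem. So $q_c$ is the smallest zero of $T'$ in $(0,1)$, or $q_c=1$ if there is none.

The zeros of $T'$ are located by the factorization
$$DT=\frac{\cos\alpha}{64\sin^3\alpha}\;\frac{\theta_1'(0)^2\,\theta_2'(\alpha)\,\theta_3'(\alpha)\,\theta_4'(\alpha)}{\theta_1'(\alpha)^3},\tag{4.2}$$
which is proved in Appendix A. We also need the following fact.

**• Aperiodicity.** The series $X$ is analytic at every point of the circle $|t|=t_c$ other than $t_c$.

We use the classical removal of tadpoles. After cutting the root edge of the tetravalent map, $1+\sum_nQ_nt^n$ counts oriented diagrams with two legs. In such a diagram, an edge joining a vertex to itself bounds a face of degree one. Deleting it and erasing its vertex gives a smaller diagram.

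Two such deletions commute, so repeated deletion leads to a unique core. The diagram is recovered by inserting, in each edge of the core, a diagram whose own core is a bare edge. These inserted diagrams are sequences of decorated tadpoles. Their generating function satisfies $\mathcal A=1/(1-Q_1t\mathcal A)$. A core with $n$ vertices has $2n+1$ edges, so
$$1+\sum_nQ_nt^n=\mathcal A(t)\,\hat Q\big(t\mathcal A(t)^2\big),$$
where $\hat Q$ has nonnegative coefficients.

The series $\hat Q$ has radius at least $t_c\mathcal A(t_c)^2$. The function $\mathcal A$ is analytic off $[1/(4Q_1),\infty)$, and $t_c\le1/(4Q_1)$. At every point $t\ne t_c$ of the circle we have $|\mathcal A(t)|<\mathcal A(t_c)$. So $\sum_nQ_nt^n$ is analytic there, and by (2.3) so is $X$.

### 4.2. The critical line $0\le\omega\le2$

Here $\alpha\in[\pi/4,\pi/2]$. By Appendix A, the right-hand side of (4.2) does not vanish for $0<q<1$. Hence $q_c=1$.

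Write $q=e^{-1/w}$. The Poisson summation formula (A.2) gives
$$S=\frac{2\lambda w}{\tan(\lambda/2)}\,(1+\mathcal B),\qquad \mathcal B=\frac{2\pi}{\lambda}\,\frac{\sum_{m\in\mathbb Z}(-1)^m\,m\,e^{-2\pi m(\pi m+\lambda)w}}{\sum_{m\in\mathbb Z}(-1)^m\,e^{-2\pi m(\pi m+\lambda)w}},$$
with the obvious limit at $\lambda=0$. Therefore $\mu_*T=(1-w\partial_w)(1+\mathcal B)^{-1}$. Set $\beta=2\pi(\pi-\lambda)$. Isolating the terms $m=\pm1$, we get
$$1-\mu_*T=(1-w\partial_w)\Big(\frac{4\pi}{\lambda}\,e^{-2\pi^2w}\sinh(2\pi\lambda w)\Big)+O\big(|w|^3e^{-2\operatorname{Re}(\beta w)}\big).\tag{4.3}$$
This holds as $\operatorname{Re}w\to\infty$ with $\operatorname{Im}w$ bounded. It also holds for complex $\lambda$ with $\lambda w$ bounded and $|\arg w|\le\pi/4$, which will be used in Section 4.4.

It follows that $t_c=1/\mu_*$. Moreover $\ell=-\log(1-T/t_c)$ satisfies
$$\ell=\beta w-a\log w+\text{const}+O(1/w),\qquad \frac{d\ell}{dw}=\beta+O(1/w),$$
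with $a=1$ if $\lambda>0$ and $a=2$ if $\lambda=0$.

So $w\mapsto\ell$ is injective on a half-strip $\operatorname{Re}w>w_0$, $|\operatorname{Im}w|<2\pi/\beta$. Its image contains all $\ell$ with large real part and $|\operatorname{Im}\ell|\le\pi$. The inverse map continues $q(t)$ to a neighborhood of $t_c$ slit along $[t_c,\infty)$. In that neighborhood, as $t\to t_c$,
$$-\log q\sim\frac\beta\ell,\qquad\chi\sim\frac{\beta}{(1-t/t_c)\,\ell^2},\qquad S=O(\ell),\qquad\text{where }\ell=-\log(1-t/t_c).\tag{4.4}$$

Combining this with aperiodicity and (4.1), we see that $q$ is analytic and $|q|<1$ in a slit disk $\{|t|<t_c+\delta\}\setminus[t_c,\infty)$. The transfer theorem [12, Chapter VI] applied to $\chi$ gives
$$Z_n\,t_c^n\sim\frac{\beta}{n^3\log^2n}.\tag{4.5}$$
Since $Q_n=2nZ_n$, this is (1.2).

### 4.3. The phase $\omega>2$

Now $\alpha=\pi/2-\mathrm i\eta/2$. By Appendix A, the only factor of (4.2) that can vanish for $0<q<e^{-\eta}$ is $\theta_2'(\alpha)=-\theta_1'(\mathrm i\eta/2)$. In this range it is a nonvanishing multiple of
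$$\coth\frac\eta2-4\sum_{m\ge1}\frac{q^m\sinh m\eta}{1-q^m}.\tag{4.6}$$
This expression decreases from a positive value to $-\infty$, with negative derivative. So $q_c$ is its unique zero in $(0,e^{-\eta})$. This zero is simple and depends analytically on $\eta$.

We deduce that $1/\mu=t_c=T(q_c)$, and that in a slit neighborhood of $t_c$
$$\log\frac q{q_c}\sim-\Big(\frac{2t_c}{|D^2T(q_c)|}\Big)^{1/2}\Big(1-\frac t{t_c}\Big)^{1/2}.$$
Aperiodicity and the transfer theorem give (1.3), with $C^2=2t_c/(\pi|D^2T(q_c)|)$.

### 4.4. The transition at $\omega=2$

Set $\varphi=\pi\eta w$. By (A.2), the equation $\theta_1'(\mathrm i\eta/2)=0$ takes the form
$$\eta\sin\varphi+\pi\cos\varphi=O\big(e^{-4\pi^2\operatorname{Re}w}\big),$$
where both sides are analytic. Let $\eta$ be small, in the sector $|\arg\eta|<\pi/8$. By Rouché's theorem there is a unique solution near $\pi/2$. It is analytic in $\eta$ and satisfies
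$$\varphi=\frac\pi2+\arctan\frac\eta\pi+O(e^{-c/|\eta|}).$$
For real $\eta$, this solution is real and smaller than $\pi$, which means $q<e^{-\eta}$. It therefore corresponds to $q_c$.

We have $w=1/(2\eta)+1/\pi^2+O(\eta^2)$. Substituting in (4.3) with $\lambda=\mathrm i\eta$ gives, throughout the sector,
$$\mu_*t_c-1\sim8\pi^2\,w\,e^{-2\pi^2w}\sim\frac{4\pi^2}{e^2\eta}\,e^{-\pi^2/\eta}.$$
This proves (1.4). By Cauchy's estimates in the sector, every $\omega$-derivative of $\log\mu-\log\mu_*$ tends to $0$ as $\omega\downarrow2$. So $\log\mu$ is $C^\infty$ at $\omega=2$. It is not analytic there, since it equals $\log\mu_*$ on one side only.

## 5. Statistics of the heights

### 5.1. Localization for $\omega>2$

Two distinct uniform vertices have height difference $m$ with probability $[t^n]G_m/[t^n]X$. Set
$$e_m=\frac{|m|\,q^{|m|}}{1-q^{|m|}}\quad(m\neq0),\qquad e_0=\frac{DS}{S}=2(\omega+2)\,t\,S.$$
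By (2.6),
$$D_tG_m=\chi\cdot(\delta_{m,0}+e_{m-1}-2e_m+e_{m+1})-\delta_{m,0}.$$
The $e_m$ are analytic in a slit disk and continuous at $t_c$, while $\chi\sim\text{const}\cdot(1-t/t_c)^{-1/2}$. So the probability converges to
$$\big(\delta_{m,0}+e_{m-1}-2e_m+e_{m+1}\big)\big|_{q=q_c}.\tag{5.1}$$
These limits sum to $1$ and decay exponentially, as announced.

### 5.2. A second moment estimate for $\omega\le2$

Fix $x>0$, and set
$$\varepsilon_n=\frac{\beta}{\log n},\qquad d=\lfloor x/\varepsilon_n\rfloor,\qquad\kappa=\frac1{e^x-1}.$$
Let $I$ be an interval of $d$ heights, with $A$ and $B$ as in (2.2). Denote by $N_J$ the number of vertices with height in $J$, and let $N=n+2$. We shall prove that
$$\mathbb E\sum_{I}\Big(\frac{N_AN_B-\kappa\,N_IN}{N^2}\Big)^2=o(\log n),\tag{5.2}$$
where the sum runs over all positions of $I$.

Write $[f]_n=t_c^n[t^n]f$. By the definition of $\mathcal F$, the quantity $[\partial_A^a\partial_I^b\partial_B^c\mathcal F]_n$ at $u\equiv1$ equals $Z_nt_c^n$ times the expectation of $\sum_I(N_A)_a(N_I)_b(N_B)_c$, where the brackets denote falling factorials. On a derivative of order $r$ of $\mathcal F$, the operator $\partial_{\mathbb Z}$ acts at $u\equiv1$ as $D_t+2-r$.

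Summing (2.6) gives
$$\partial_I^2\mathcal F=dX+2E_0-2E_d,\qquad\partial_A\partial_I\mathcal F=\partial_B\partial_I\mathcal F=E_d-E_0 .$$
Define
$$K=\frac{q^d}{1-q^d},\qquad\Theta=D_t(E_d-E_0)=\chi\,\big(2(\omega+2)tS-dK\big),\qquad\Psi=d+D_t\,\partial_I^2\mathcal F=d\chi-2\Theta .$$

The level identity reads $\partial_A\partial_B\mathcal F=-\log(1-e^\Lambda)$, with
$$\Lambda=\sum_{k\in I}\log(tu_k)+\partial_I\partial_{\mathbb Z}\mathcal F.$$
Since it holds for arbitrary weights, we may differentiate it before setting $u\equiv1$. We have $\partial_I\Lambda=\Psi$ and $\partial_A\Lambda=\partial_B\Lambda=\Theta$. One derivative gives
$$\partial_A\partial_I\partial_B\mathcal F=K\Psi.\tag{5.3}$$
In particular $\partial_A\partial_B\Lambda=(D_t-1)(K\Psi)$. Two derivatives, together with $D_tK=K(1+K)\,d\chi$, then give
$$\partial_A^2\partial_B^2\mathcal F=(D_t-1)(K^2\Psi)-K^2(1+K)\,d\chi\,\Psi+K(1+K)\,\Theta^2.\tag{5.4}$$

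We extract coefficients with the usual contour in the variable $\zeta=t/t_c$. It consists of:

- the arc $|\zeta-1|=1/n$, $|\arg(\zeta-1)|\ge\pi/4$;
- the two segments $\zeta=1+re^{\pm\mathrm i\pi/4}$, $1/n\le r\le r_0$, for a small fixed $r_0$;
- a closing arc centered at $0$, whose radius is larger than $1$.

By (4.4), on this contour we have $\log|q|\le-c/\log n$ and $S=O(\log n)$. Hence $K$ is bounded uniformly in $n$, and $|\Psi|+|\Theta|\le Cd\,(1+|\chi|)$. Also $K\to\kappa$ uniformly on the portions where $n|\zeta-1|$ stays bounded.

Suppose that $|f|\le C(1+|\chi|)^j$ on the contour, with $j=1$ or $2$. Since $|\zeta|^{-n}\le e^{-cnr}$ on the segments, Cauchy's formula and (4.4) give
$$[f]_n=O\big(n^{j-1}/\log^{2j}n\big).$$
The $O$ becomes $o$ if, in addition, $f/\chi^j\to0$ where $n|\zeta-1|$ is bounded. Therefore:

- $[K^i\Psi]_n=O(1/\log n)$ for $i=0,1,2$;
- the last two terms of (5.4) have coefficient $O(n/\log^2n)$;
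- $[(K-\kappa)^2\Psi]_n=o(1/\log n)$.

Now expand the square in (5.2), and multiply by $N^4Z_nt_c^n$. Replacing squares by falling factorials changes the result by at most
$$2N\,[-\log(1-q^d)]_n+\kappa^2\,d\,N^3Z_nt_c^n=O(1/\log n).$$
Using (5.3), (5.4) and $[\Psi]_n=n[\partial_I^2\mathcal F]_n$, we are left with
$$(n-1)[K^2\Psi]_n-2\kappa N[K\Psi]_n+\kappa^2\frac{N^2}{n}[\Psi]_n+O\Big(\frac n{\log^2n}\Big)=n\,[(K-\kappa)^2\Psi]_n+O\Big(\frac n{\log^2n}\Big).$$
This is $o(n/\log n)$. By (4.5), $N^4Z_nt_c^n\sim\beta n/\log^2n$, and (5.2) follows.

### 5.3. The logistic profile

Let $x_n=\varepsilon_nd$, which tends to $x$. Multiplying (5.2) by $\varepsilon_n$ gives
$$\mathbb E\int_{\mathbb R}\Big(\Pi_n(y)\big(1-\Pi_n(y+x_n)\big)-\kappa\,\big(\Pi_n(y+x_n)-\Pi_n(y)\big)\Big)^2dy\longrightarrow0 .$$
Nondecreasing functions from $\mathbb R$ to $[0,1]$ form a compact set for local $L^1$ convergence. Let $\Pi$ be the right-continuous version of any subsequential limit in law of $\Pi_n$. Almost surely, for all rational $x>0$ and almost every $y$,
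$$\Pi(y+x)\big(1-\Pi(y)\big)=e^x\,\Pi(y)\big(1-\Pi(y+x)\big).\tag{5.5}$$
By right-continuity this holds for all $x>0$ and all $y$.

The centering at the median gives $\Pi\le1/2$ on $(-\infty,0)$ and $\Pi\ge1/2$ on $[0,\infty)$. If $y<0\le y+x$, the left-hand side of (5.5) is thus positive. Hence $0<\Pi<1$ everywhere. Then (5.5) shows that $\Pi/(1-\Pi)$ is a constant multiple of $e^y$, and the centering forces this constant to be $1$.

The limit is therefore the logistic distribution function. As it is deterministic and continuous, the convergence holds uniformly in $y$ and in probability. This proves (1.5).

## 6. Conclusion

We have established the phase diagram of the six-vertex model on random planar maps for all $\omega\ge0$. It consists of a $c=1$ line and a phase with the exponent of pure gravity, separated by a transition of infinite order. Along the line, the enumeration exponents and the shape of the height profile do not change, while the width of the profile varies as $1/(\pi-\lambda)$.

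The gasket decomposition has positive weights only for $\omega\ge2$. Its outcome (2.2), however, is polynomial in $\omega$ and involves only series with nonnegative coefficients for all $\omega\ge0$. This is what makes the whole line accessible, and it suggests that (2.2) should have a direct bijective proof.

Our results concern heights on the scale $\log n$. They do not address the expected convergence of the height function to a Gaussian free field on a critical Liouville surface.

## Appendix A. Properties of the theta functions

We use the Jacobi functions $\theta_1,\dots,\theta_4$ of [13], with quasi-periods $\pi,\pi\tau$ and nome $q^{1/2}=e^{\mathrm i\pi\tau}$. For $\theta=\theta_1$ and $L=\theta'/\theta$, we have
$$\theta(v+\pi\tau)=-q^{-1/2}e^{-2\mathrm iv}\theta(v),\qquad\theta''=-8D\theta,\qquad L(v)=\cot v+4\sum_{m\ge1}\frac{q^m\sin2mv}{1-q^m}.$$
The last formula implies
$$L(v)=-\mathrm i-2\mathrm i\sum_{m\ne0}\frac{e^{2\mathrm imv}}{1-q^m},\qquad0<\operatorname{Im}v<\pi\operatorname{Im}\tau.\tag{A.1}$$
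For $q=e^{-1/w}$, Poisson summation gives
$$\theta(v)=\sqrt{2\pi w}\,\sum_{m\in\mathbb Z}(-1)^m\,e^{-2w(v-\pi/2-\pi m)^2}.\tag{A.2}$$

**Proof of (4.2).** The heat equation gives $-8DL=L''+2LL'$. Applying it twice,
$$64\,L^3D^2(1/L)=2L''^2-LL''''-4L^2L'''-4L^3L''.$$
Let $\wp$ be the Weierstrass function with the same periods, and $\mathsf e_1,\mathsf e_2,\mathsf e_3$ its values at the half-periods. We have $L''=-\wp'$, $\wp'''=12\wp\wp'$ and $\wp'^2=4\prod_i(\wp-\mathsf e_i)$. So the right-hand side equals
$$4\wp'\Big(L^3+\frac{\wp''}{\wp'}L^2+3\wp L+\frac{\wp'}2\Big)=4\wp'\prod_{i=1}^3\Big(L+\frac{\wp'}{2(\wp-\mathsf e_i)}\Big).$$
Since $\wp-\mathsf e_i$ is proportional to $\theta_{i+1}^2/\theta_1^2$, the three factors are the functions $\theta_{i+1}'/\theta_{i+1}$. Moreover $\wp'=-2\theta_1'(0)^2\theta_2\theta_3\theta_4/\theta_1^3$. Formula (4.2) now follows from
$$T=-\frac{\cos\alpha}{8\sin^3\alpha}\,D\big(1/L(\alpha)\big).$$

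**Real argument.** Let $0<q<1$. Up to positive constants,
$$\theta_1(v)=\sin v\prod_{m\ge1}(1-2q^m\cos2v+q^{2m}),\qquad\theta_4(v)=\prod_{m\ge1}(1-2q^{m-1/2}\cos2v+q^{2m-1}).$$
We also have $\theta_2(v)=\theta_1(\pi/2-v)$ and $\theta_3(v)=\theta_4(\pi/2-v)$. Each factor is increasing on $(0,\pi/2)$, so no $\theta_i'$ vanishes there.

At $v=\pi/2$, the same products show that $\theta_1',\theta_3',\theta_4'$ have simple zeros, while $\theta_2'\ne0$. Thus, for $0<\alpha\le\pi/2$, both $S$ and (4.2) are finite and nonzero, the endpoint being understood as a limit.

**The argument $\alpha=\pi/2-\mathrm iy$, with $y=\eta/2$.** Up to signs, the derivatives $\theta_1',\theta_2',\theta_3',\theta_4'$ at $\alpha$ are $\theta_2',\theta_1',\theta_4',\theta_3'$ at $\mathrm iy$.

The functions $\theta_2(\mathrm iy)$ and $\theta_3(\mathrm iy)$ are positive combinations of hyperbolic cosines. They and their derivatives are therefore nonzero for $y>0$. In particular $S$ is finite and nonzero, and $T$ is analytic on $[0,1)$.

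The condition $q<e^{-\eta}$ means $y<y_1:=\pi\operatorname{Im}\tau$. In this range $\theta_1(\mathrm iy)\neq0$, and the expansion of $L$ gives (4.6).

Finally, by the product formula, $\log|\theta_4(\mathrm iy)|$ is strictly concave on $[0,y_1/2)$ and on $(y_1/2,y_1]$. Its derivative is $0$ at $y=0$ and, by quasi-periodicity, $2$ at $y=y_1$. So this derivative does not vanish inside either interval. At $y=y_1/2$, the zero of $\theta_4$ is simple. Hence $\theta_4'(\mathrm iy)\ne0$ for all $0<y<y_1$.
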